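\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\mathbf g}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cc}{\mathcal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of large measures]{Rigidity of large invariant measures for abelian actions without rank one factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^{1+\theta}$ action of $\Z^k$ on an infranilmanifold, whose homotopy data is an Anosov action without rank one factors, has exactly one invariant measure over Haar measure. This measure is absolutely continuous, it has the Lyapunov exponents of the algebraic action, and the semi-conjugacy is a measurable isomorphism. Multiple and proportional exponents, resonances and Jordan blocks are all allowed. Two conjectures of Katok and Rodriguez Hertz follow. The main step holds on any compact manifold: the non-zero exponents of a mixing higher rank algebraic action occur, with their multiplicities, in every smooth action that has it as a measurable factor.
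\end{abstract}
\maketitle

\section{Introduction}

This paper belongs to the theory of non-uniform measure rigidity begun in \cite{KK,KRH1,KKRH}. Its subject is a smooth $\Z^k$ action that is merely homotopic to an algebraic Anosov action. Such an action need not have Anosov elements, but it is semi-conjugate to the algebraic one, and we ask for its invariant measures that project to Haar measure.

For Cartan actions on tori the answer is in \cite{KK,KRH1}. Katok and Rodriguez Hertz \cite{KRH2} proved absolute continuity when the algebraic exponents are simple and pairwise non-proportional. They proved uniqueness on infratori when there are also no resonances. They conjectured that uniqueness survives resonances \cite[Section 2.2]{KRH2}, and that absolute continuity and equality of exponents hold for all totally non-symplectic data \cite[Section 9.3]{KRH2}; for the semisimple non-resonant case they outlined an argument. We prove both conjectures under a weaker assumption, the absence of rank one factors.

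Two other results are close to ours. If the action is $C^\infty$ and has an Anosov element, the same assumption makes the semi-conjugacy a diffeomorphism \cite{FKS,RHW}. Those proofs start from a bi-H\"older conjugacy, which we do not have. With no hyperbolicity assumption, Brown, Rodriguez Hertz and Wang \cite{BRHW} showed that a coarse exponent carrying entropy in a measurable factor is a coarse exponent of the whole system. This determines exponents up to positive multiples and does not bound multiplicities. For algebraic factors, Theorem~\ref{factor} gives the exact exponents and the bound.

The proof has three new ingredients.
\begin{itemize}
\item A \emph{uniform continuity theorem}, Theorem~\ref{cont}. It controls a measurable function of one transverse coordinate on an entire unstable leaf, whatever happens in the other directions, and it replaces the synchronizing time change of \cite{KKRH}.
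\item A \emph{linearity theorem}, Theorem~\ref{lin}, applied to two filtrations with one-dimensional steps. This removes the need for normal forms, and with it all conditions on resonances.
\item An \emph{induction on spaces of functions}, in Proposition~\ref{graded}, which deals with Jordan blocks in the proof of uniqueness.
\end{itemize}

\section{Formulation of results}

Throughout, $\alpha$ is an action of $\Z^k$, $k\ge2$, by $C^{1+\theta}$ diffeomorphisms, $0<\theta\le1$, of a compact manifold $M$. Invariant measures are Borel probabilities. The Lyapunov exponents of an ergodic measure are linear functionals on $\R^k$, and we count them with multiplicity.

\subsection{Actions on tori and nilmanifolds}
Let $M$ be an infranilmanifold with Haar measure $\mu_0$. Let $\alpha_0$ be an \emph{Anosov} action on $M$ by affine automorphisms, that is, one with an Anosov element. We say that $\alpha$ has \emph{homotopy data} $\alpha_0$ if there is a continuous map $p:M\to M$, homotopic to the identity, with $p\circ\alpha=\alpha_0\circ p$. This is the setting of \cite[Section 2.2]{KRH2}, with translation parts allowed in $\alpha_0$. An $\alpha$-invariant measure $\mu$ is \emph{large} if $p_*\mu=\mu_0$.

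A finite index subgroup of $\alpha_0$ lifts to a nilmanifold covering $M$. We say that $\alpha_0$ has a \emph{rank one factor} if this lift has an algebraic factor of positive dimension on which a finite index subgroup acts through a cyclic group.

\begin{theorem}\label{main}
Let $\alpha_0$ be an Anosov action on an infranilmanifold without rank one factors, and let $\alpha$ have homotopy data $\alpha_0$. Then:
\begin{enumerate}
\item $\alpha$ has exactly one large invariant measure $\mu$;
\item $\mu$ is absolutely continuous;
\item the Lyapunov exponents of $(\alpha,\mu)$ are those of $\alpha_0$, with the same multiplicities;
\item $p$ is injective on a set of full $\mu$-measure, so it is a measurable isomorphism between $(\alpha,\mu)$ and $(\alpha_0,\mu_0)$.
\end{enumerate}
\end{theorem}

An Anosov action is \emph{totally non-symplectic} if no two of its exponents are negatively proportional. The exponents of a rank one factor are non-zero multiples of one functional and add up to zero, so such an action has no rank one factor. This gives both conjectures.

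\begin{corollary}
The conclusions of Theorem~\ref{main} hold for every totally non-symplectic $\alpha_0$, and in particular for the strongly simple actions of \cite{KRH2}.
\end{corollary}

\begin{remark}
The assumption on factors cannot be dropped. Let $\alpha_0$ be a product in which one factor is generated by a hyperbolic automorphism of $\mathbb T^2$. Replace that automorphism by a nearby diffeomorphism whose measure of maximal entropy is singular. The resulting action has a singular large measure.
\end{remark}

\subsection{Measurable factors}
Let $G$ be a connected Lie group, $\Lambda$ a discrete cocompact subgroup, and $\mu_0$ the Haar probability on $M_0=G/\Lambda$. Let $\alpha_0$ be a $\Z^k$ action on $M_0$ by affine maps, that is, compositions of automorphisms and left translations.

\begin{theorem}\label{factor}
Suppose that the restriction of $\alpha_0$ to some subgroup $\Sigma\cong\Z^2$ is mixing. Let $\mu$ be an ergodic invariant measure for $\alpha$, and let $p:M\to M_0$ be a measurable map with $p_*\mu=\mu_0$ and $p\circ\alpha=\alpha_0\circ p$ a.e. Then:
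\begin{enumerate}
\item every non-zero exponent of $\alpha_0$ is an exponent of $(\alpha,\mu)$, with at least the same multiplicity;
\item if $\dim M$ does not exceed the number of non-zero exponents of $\alpha_0$, then these are exactly the exponents of $(\alpha,\mu)$, and $\mu$ is absolutely continuous.
\end{enumerate}
\end{theorem}

Here $M$ is arbitrary, $p$ need not be continuous, and $\mu$ may have zero exponents.

\subsection{Technical results and structure of the proofs}
Let $g$ be an automorphism of a Lebesgue probability space $(X,\mu)$. For a measurable partition $\xi$ put $\xi_n=g^{-n}\xi$.

\begin{definition}
The partition $\xi$ is \emph{admissible} if $\xi_n$ increases to the partition into points and $h(\xi):=H(\xi_1|\xi)$ is finite. Its \emph{relation} $R$ is the set of pairs $(x,y)$ with $y\in\xi_n(x)$ for some $n\in\Z$.
\end{definition}

Statements about $R$ are always meant \emph{a.e.}: they hold for all related points in some set of full measure.

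\begin{definition}
Let $v:R\to\R$ and $\Delta:R\to(0,\infty)$ be measurable, with
\[
v(x,z)=v(x,y)+\Delta(x,y)v(y,z),\qquad \Delta(x,z)=\Delta(x,y)\Delta(y,z).
\]
An automorphism $b$ preserving $R$ \emph{dilates} $v$ by a function $J_b>0$ if
\[
v(bx,by)=J_b(x)v(x,y),\qquad \Delta(bx,by)=J_b(x)\Delta(x,y)/J_b(y).
\]
We call $v$ a \emph{coordinate} if $g$ dilates it and $v(x,\cdot)$ is bounded on $\xi(x)$ for a.e.\ $x$. A coordinate is \emph{additive} if $\Delta=1$. It is \emph{trivial at $x$} if $v(x,\cdot)=0$ a.e.\ for the conditional measure $\mu^\xi_x$. To \emph{rescale} $v$ is to replace $v,\Delta$ by $c(x)v$ and $c(x)\Delta/c(y)$, with $c>0$ measurable.
\end{definition}

Both technical theorems concern the following situation.
\begin{itemize}
\item[$(*)$] $v$ is a coordinate and $\psi$ is an additive coordinate, which $g$ dilates by a constant $\rho>1$. The coordinate $\psi$ is non-trivial at a.e.\ point, and $v(x,y)=0$ implies $\psi(x,y)=0$.
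\end{itemize}
Thus on each leaf $\psi$ is a non-constant measurable function of $v$.

\begin{theorem}\label{cont}
Assume $(*)$. For all $\e>0$ and $0<s<T$ there is $\delta>0$ such that
\[
\pi\{|v|\le\delta,\ s\le|\psi|\le T\}\le\e
\]
for every probability $\pi$ on $R$ with both marginals equal to $\mu$.
\end{theorem}

\begin{theorem}\label{lin}
Assume $(*)$. Let $a$ be an automorphism that commutes with $g$, preserves $R$ and $\psi$, and dilates $v$. Suppose that all $a$-invariant sets are $\xi$-measurable. Then $v$ can be rescaled so that $J_a=1$ and $\Delta=1$, and
\[
\psi(x,y)=L(x)v(x,y)
\]
for a measurable function $L\neq0$. Moreover, if $X'$ has full measure, then for a.e.\ $x$ the values $v(x,y)$ with $y\in X'$ are dense in $\R$.
\end{theorem}

In the application $v$ is a coordinate in $M$, $\psi$ is a coordinate in $M_0$, and $a$ lies in a Lyapunov hyperplane of $\alpha_0$. The use of such an element to produce translations that preserve conditional measures is due to Katok and Spatzier \cite{KS}; it was applied to semi-conjugacies in \cite{KK}. We also use the method of Ledrappier and Young \cite{LY} for transverse entropies, and versions of the entropy inequality and the index argument of \cite[Lemmas 6.1 and 7.4]{KRH2}.

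\section{Preliminaries}

\subsection{Admissible partitions}
Put $\pi_n=\int\mu_x^{\xi_n}\times\mu_x^{\xi_n}\,d\mu$. We use three elementary facts.
\begin{itemize}
\item[(F1)] A Borel equivalence relation contained in $R$ equals $R$ a.e.\ if and only if it has full measure for every $\pi_n$.
\item[(F2)] If $F$ is measurable, then $F(x)-F(y)\to0$ in $\pi_n$-measure as $n\to+\infty$.
\item[(F3)] A $g$-invariant $\sigma$-algebra that is $\xi$-measurable is $\xi_n$-measurable for all $n$. Functions measurable for it are therefore constant on $R$-classes.
\end{itemize}

Let $v$ be a coordinate. Choose measurably a point $o(x)$ in each atom $\xi(x)$, and put $V(x)=v(o(x),x)$. On an atom, $V(y)-V(x)=\Delta(o(x),x)v(x,y)$. For a coordinate called $\psi$ we write $\Psi$ for this function. The partition $\xi^v$ generated by $\xi$ and $V$ is admissible, its relation is $\ker v=\{v=0\}$, and
\[
H(\xi_N|\xi^v)=Nh(\xi^v).
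\]

Let $X_v$ be the set of points at which $v$ is trivial. It is $\xi$-measurable and $gX_v\subset X_v$, so it is invariant mod $0$. By (F1) and (F3) it is the largest $R$-saturated set on which $v$ vanishes a.e. Hence every automorphism that dilates $v$ preserves $X_v$.

\subsection{General facts about entropy}
Call a measurable partition $\zeta\ge\xi$ \emph{$\delta$-thin} if, for all $x$ outside a set of measure $\delta$, we have $|v(x,\cdot)|\le\delta$ a.e.\ on $\zeta(x)$.

\begin{lemma}\label{thin}
Let $F$ be a $\xi^v$-measurable real function and $\e>0$. If $\delta$ is small, then for every $\delta$-thin $\zeta$:
\begin{enumerate}
\item there is a $\zeta$-measurable $\hat F$ with $\mu\{|F-\hat F|>\e\}<\e$;
\item $H(\xi_1|\zeta)\le h(\xi^v)+\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F=V$ take the median of $V$ on each atom of $\zeta$. Statement (1) then follows for finite sums $\sum F_i\varphi_i(V)$, with $F_i$ bounded and $\xi$-measurable and $\varphi_i$ Lipschitz. It passes to limits in measure, hence holds for all $F$.

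Since $h(\xi)<\infty$, there is a finite $\xi^v$-measurable partition $\cc D$ with $H(\xi_1|\xi\vee\cc D)<h(\xi^v)+\e/2$. By (1) and Fano's inequality, $H(\cc D|\zeta)<\e/2$ for small $\delta$. Now use $H(\xi_1|\zeta)\le H(\xi_1|\xi\vee\cc D)+H(\cc D|\zeta)$.
\end{proof}

\begin{lemma}\label{drop}
If $\psi$ is an additive coordinate dilated by a constant $\rho>1$, then $h(\xi)-h(\xi^\psi)\le\mu(X\setminus X_\psi)\log\rho$.
\end{lemma}

\begin{proof}
Let $d(x)$ be the essential diameter of $\Psi$ on $\xi(x)$. On each atom outside $X_\psi$, cut the range of $\Psi$ into at most $\rho^N+1$ intervals of length at most $d\rho^{-N}$. Call the resulting partition $\cc D$. Then
\[
Nh(\xi)=H(\xi_N|\xi)\le\mu(X\setminus X_\psi)\log(\rho^N+1)+\sum_{l<N}H\big(\xi_1|g^l(\xi_l\vee\cc D)\big).
\]
The atom of $g^l(\xi_l\vee\cc D)$ at $g^lx$ has $\psi$-diameter at most $d(x)\rho^{l-N}$. By Lemma~\ref{thin}, the terms with $N-l$ large are at most $h(\xi^\psi)+\e$, and all terms are at most $h(\xi)$. Divide by $N$ and let $N\to\infty$.
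\end{proof}

\begin{lemma}\label{rel}
Suppose that $h(\xi)=h_\mu(g)$. If $\cc A$ is a $g$-invariant $\sigma$-algebra and $h(\cc A)$ is the entropy of the corresponding factor, then $\xi\vee\cc A$ is admissible and $h(\xi\vee\cc A)=h_\mu(g)-h(\cc A)$.
\end{lemma}

\begin{proof}
Admissibility is clear. For finite $\cc P\le\xi_1$ we have $\bigvee_{n\ge1}g^n\cc P\le\xi$. So $H(\cc P|\xi\vee\cc A)$ is at most the entropy of $g$ relative to $\cc A$, which is $h_\mu(g)-h(\cc A)$ by the Abramov--Rokhlin formula. This gives one inequality.

For a finite $\cc A$-measurable $\cc Q$ put $\cc Q^N=\bigvee_{0\le l<N}g^{-l}\cc Q$. Then
\[
Nh(\xi)\le H(\cc Q^N)+\sum_{l<N}H(\xi_{l+1}|\xi_l\vee\cc Q^N).
\]
Dividing by $N$ gives $h(\xi)\le h(\cc A)+H(\xi_1|\xi\vee\bigvee_{l\in\Z}g^l\cc Q)$. Let $\cc Q$ increase to $\cc A$.
\end{proof}

\subsection{Unstable manifolds}\label{pesin}
Let $g$ be a $C^{1+\theta}$ diffeomorphism of $M$, and let $\mu$ be an invariant measure whose exponents are constant a.e. Let $\lambda_1<\dots<\lambda_\ell$ be the positive exponents, $E_j$ the Oseledets spaces, and $\lambda_0=0$. Write $x_n=g^{-n}x$. We quote the following results.

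\begin{itemize}
\item[(P1)] \cite{Ru,BP} For $x$ in a set of full measure, whose points we call \emph{regular}, and $1\le j\le\ell+1$, the set
\[
W^j(x)=\{y:\limsup\tfrac1n\log d(x_n,y_n)<-\lambda_{j-1}\}
\]
is an immersed Euclidean space tangent to $E_j\oplus\dots\oplus E_\ell$. Thus $W^1=W^u$ and $W^{\ell+1}(x)=\{x\}$. On compact subsets of $W^j(x)$, the maps $g^{-n}$ and their derivatives along $W^j(x)$ contract uniformly at any exponential rate less than $\lambda_j$.
\item[(P2)] \cite{LS,LY}, and \cite{Br} for $\theta<1$. There is an admissible partition $\xi$ with $h(\xi)=h_\mu(g)$, whose relation is $y\in W^u(x)$ and whose atoms are relatively compact in the unstable manifolds.
\item[(P3)] \cite{Le} If there is no zero exponent and Pesin's entropy formula holds for both $g$ and $g^{-1}$, then $\mu$ is absolutely continuous.
\end{itemize}
The non-ergodic cases follow by ergodic decomposition.

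Embed $M$ in a Euclidean space. For sequences of vectors write $u_n\approx_ju_n'$ if $\limsup\frac1n\log\|u_n-u'_n\|<-\lambda_j$. The next lemma is a standard type of statement, but we include a proof.

\begin{lemma}\label{coords}
Let $x$ be regular and $1\le j\le\ell$.
\begin{enumerate}
\item For $y\in W^j(x)$ there is a unique $w_j(x,y)\in E_j(x)$ with
\[
y_n-x_n\approx_jDg^{-n}_xw_j(x,y).
\]
It vanishes exactly when $y\in W^{j+1}(x)$. It is bounded on the intersection of $W^j(x)$ with any compact subset of $W^u(x)$.
\item For regular $y\in W^u(x)$ there is a unique linear isomorphism $\Delta^j_{x,y}:E_j(y)\to E_j(x)$ with $Dg^{-n}_ye\approx_jDg_x^{-n}\Delta^j_{x,y}e$ for all $e\in E_j(y)$.
\item Wherever defined, $w_j(x,z)=w_j(x,y)+\Delta^j_{x,y}w_j(y,z)$ and $\Delta^j_{x,z}=\Delta^j_{x,y}\Delta^j_{y,z}$. Both $w_j$ and $\Delta^j$ are equivariant under the derivative of any $C^{1+\theta}$ diffeomorphism commuting with $g$.
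\item For a.e.\ $x$, the map $w_j(x,\cdot)$ is a $C^1$ submersion of $W^j(x)$ onto $E_j(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s>0$ not be an exponent. Let $P$ be the Oseledets projection to the spaces with exponent less than $s$, and $P'=I-P$. Suppose that $u_n\in T_{x_n}M$, that $\|u_0\|\le C$, and that $e_n=u_{n+1}-Dg^{-1}u_n$ satisfies $\|e_n\|\le Ce^{-sn}$. Put $w=Pu_0+\sum_{l\ge0}Dg^{l+1}Pe_l$. Then
\[
u_n-Dg^{-n}w=Dg^{-n}P'u_0+\sum_{l<n}Dg^{l+1-n}P'e_l-\sum_{l\ge n}Dg^{l+1-n}Pe_l .
\]
By regularity of $x$, for each $\e>0$ there is $K=K(x,s,\e)$ such that
\begin{equation}\label{shadow}
\|w\|\le KC,\qquad\|u_n-Dg^{-n}w\|\le KCe^{-(s-\e)n}.
\end{equation}

For (1), let $u_n$ be the orthogonal projection of $y_n-x_n$ to $T_{x_n}M$. If $\|y_n-x_n\|=O(e^{-rn})$, then both $e_n$ and $y_n-x_n-u_n$ are $O(e^{-(1+\theta)rn})$. Take $r$ slightly below $\lambda_j$ and $s$ slightly above it. Since $u_n$ decays at rate at least $\lambda_j$, \eqref{shadow} forces $w\in E_j(x)$. Uniqueness is clear, and the description of the zeros is (P1).

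On a compact subset of $W^u(x)$ the bound $O(e^{-rn})$ is uniform for some $r>0$. If $y\in W^j(x)$ and $s<\min((1+\theta)r,\lambda_j)$, then $w=0$, and \eqref{shadow} improves the uniform rate to $s-\e$. After finitely many steps $r$ is close to $\lambda_j$, and \eqref{shadow} bounds $w_j$.

For (2), apply \eqref{shadow} to the projection of $Dg_y^{-n}e$. The errors are $O(d(x_n,y_n)^\theta\|Dg^{-n}_ye\|)$, which decays at a rate larger than $\lambda_j$. Statement (3), and the invertibility in (2), follow from uniqueness.

Finally, $w_j(x,y)=\lim Dg^nP_j(y_n-x_n)$, where $P_j$ is the orthogonal projection to $T_{x_n}M$ followed by the Oseledets projection to $E_j(x_n)$. By (P1) and the estimate used for (2), the derivatives in $y$ converge locally uniformly. The derivative at $y=x$ is the Oseledets projection, so $w_j(x,\cdot)$ is a submersion near $x$. Equivariance and Poincar\'e recurrence give (4).
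\end{proof}

\section{Proof of Theorem~\ref{cont}}

We may assume $\e<1/2$, and it suffices to obtain the bound $8\e$. Replacing $g$ by a power, assume that $\rho\ge2T/(\e s)$.

\subsection{Boxes}
Let $d(x)$ be the essential diameter of $v(x,\cdot)$ on $\xi(x)$. By $(*)$, $0<d<\infty$ a.e. Multiply $V$ by a $\xi$-measurable function so that it has essential diameter $1$ on every atom of $\xi$. Let $D_l(x)$ be its essential diameter on $\xi_l(x)$. Then $D_l$ is non-increasing in $l$, and for $y\in\xi(x)$
\begin{equation}\label{ratio}
|V(y)-V(x)|/D_l(x)=|v(g^lx,g^ly)|/d(g^lx).
\end{equation}
Given a positive integer $m$, put $\kappa_0=0$ and $\kappa_{l+1}=m+\lceil-\log_2D_l\rceil$. The sequence $\kappa_l(x)$ is non-decreasing, and $\kappa_{l+1}$ is $\xi_l$-measurable. Define integers $q_l$ by
\[
T\rho^{-l}/\e\le2^{-q_l}<2T\rho^{-l}/\e .
\]
Then $2^{-q_{l+1}}<s\rho^{-l}$ and $2^{q_{l+1}-q_l}<2\rho$.

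Let $t=(t_1,t_2)$ be uniformly distributed in $[0,1)\times[0,2^{-q_0})$. Let $\cc V_\kappa$ be the partition of $X$ according to the dyadic interval of length $2^{-\kappa}$ containing $V+t_1$. Let $\cc Q_l$ be defined in the same way by $\Psi+t_2$ and the length $2^{-q_l}$. For fixed $x$, write $|\cdot|$ for $\mu_x^\xi$, and $B(\kappa,l)$ for the atom of $\xi\vee\cc V_\kappa\vee\cc Q_l$ containing $x$. Put
\[
A_l=\xi_l(x),\qquad B_l=B(\kappa_l(x),l),\qquad B'_l=B(\kappa_{l+1}(x),l).
\]
Thus $B_l\supset B_l'\supset B_{l+1}$. The quantity
\[
Y_l(x)=\log\big(|B_l'|/|B_{l+1}|\big)\ge0
\]
measures how far the box $B_l'$ is from determining the next digit of $\Psi$. We write $\E$ for integration over $x$ and $t$.

\subsection{A telescoping estimate}
\begin{lemma}\label{tele}
If $m$ is large, then $\E Y_l\le2\e^2$ for infinitely many $l$.
\end{lemma}

\begin{proof}
Put
\[
I_l=\log\frac{|B_l|}{|A_l\cap B_l|},\quad
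K_l=\log\frac{|A_l\cap B_l'|}{|A_{l+1}\cap B_{l+1}|},\quad
Z_l=\log\frac{|A_l\cap B'_l|/|A_l\cap B_l|}{|B_l'|/|B_l|}.
\]
Then $I_0=0$ and $Y_l+Z_l+I_{l+1}-I_l=K_l$. Hence
\begin{equation}\label{sum}
\sum_{l<N}Y_l+\sum_{l<N}Z_l+I_N=\sum_{l<N}K_l .
\end{equation}
Let $h'=h(\xi^v)$. We estimate $Z_l$, $I_N$ and $K_l$ in turn.

\emph{The term $Z_l$.} The sets $A_l\cap B_l$ form a countable partition of each atom of $\xi$, and $\kappa_{l+1}$ is constant on each of them. The mean of $Z_l$ over such a set is the relative entropy of two probability vectors, and the mean of $e^{-Z_l}$ is at most $1$. So $Z_l$ has integrable negative part and $\E Z_l\ge0$.

\emph{The term $I_N$.} Work in one atom of $\xi$, and let $A$ be an atom of $\xi_N$ in it. On $A$ the function $\kappa_N$ has a constant value $\kappa$. With $\eta(r)=-r\log r$,
\[
\int_AI_N\,d\mu_x^\xi=\int\eta\big(\mu_x^\xi(A\,|\,\cc V_\kappa\vee\cc Q_N)\big)\,d\mu^\xi_x\ \ge\int\eta\big(\mu_x^\xi(A\,|\,V)\big)\,d\mu^\xi_x .
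\]
This is Jensen's inequality; it applies because, by $(*)$, $\Psi$ is a function of $V$ on the atom. Summing over $A$ gives $\E I_N\ge H(\xi_N|\xi^v)=Nh'$.

\emph{The term $K_l$.} Let $\zeta_l$ be the partition with atoms $\xi_l(x)\cap\cc V_{\kappa_{l+1}(x)}(x)$. For fixed $t$,
\[
\int K_l\,d\mu=H(\xi_{l+1}\vee\cc Q_{l+1}|\zeta_l\vee\cc Q_l)\le H(\xi_1|g^l\zeta_l)+H(\cc Q_{l+1}|\zeta_l\vee\cc Q_l).
\]
By \eqref{ratio}, $|v(x,\cdot)|\le2^{-m}d(x)$ on the atom of $g^l\zeta_l$ at $x$. So these partitions become arbitrarily thin as $m\to\infty$, uniformly in $l$ and $t$. Given $\e'>0$, Lemma~\ref{thin} bounds the first term by $h'+\e'$ for large $m$.

The function $\Psi\circ g^l-\rho^l\Psi$ is $\xi_l$-measurable. So Lemma~\ref{thin} also gives a $\zeta_l$-measurable $\hat\Psi$, independent of $t_2$, with $|\hat\Psi-\Psi|\le\e'\rho^{-l}$ outside a set of measure $\e'$. On average over $t_2$, the function $\hat\Psi$ predicts the cell of $\cc Q_{l+1}$ with error probability at most $\e'(1+\e\rho/T)$. A cell of $\cc Q_l$ contains at most $2\rho$ cells of $\cc Q_{l+1}$. By Fano's inequality, the mean of the second term therefore tends to $0$ with $\e'$, uniformly in $l$.

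Thus $\E K_l\le h'+\e^2$ for all $l$ if $m$ is large. Now \eqref{sum} gives $\sum_{l<N}\E Y_l\le N\e^2$ for every $N$.
\end{proof}

\subsection{Conclusion of the proof}
Fix $m$ as in the lemma, and choose $\delta$ with $\mu\{2^{m+1}\delta/d>\e\}<\e$. This choice does not depend on $\pi$. Given $\pi$, take $l$ as in the lemma, so large that $\pi\{y\notin\xi_{-l}(x)\}<\e$.

Let $\tau(x)$ be the least $\kappa\ge0$ such that one cell of $\cc Q_{l+1}$ fills at least the fraction $1-\e$ of $B(\kappa,l)$. Call that cell $C(x)$. The sets $B(\tau,l)$ partition $\{\tau<\infty\}$, so
\begin{equation}\label{guess}
\mu\{\tau(x)<\infty,\ x\notin C(x)\}\le\e .
\end{equation}
If $Y_l(x)\le\e$, then $\tau(x)\le\kappa_{l+1}(x)$.

Let $(x,y)$ have distribution $(g^{-l}\times g^{-l})_*\pi$, independently of $t$. We must bound the probability of the event
\[
|v(g^lx,g^ly)|\le\delta,\qquad s\rho^{-l}\le|\psi(x,y)|\le T\rho^{-l}.
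\]
Remove from this event the cases in which one of the following fails.
\begin{itemize}
\item $y\in\xi(x)$. This costs $\e$.
\item $2^{m+1}\delta/d(g^lx)\le\e$. This costs $\e$.
\item $y\in\cc V_{\kappa_{l+1}(x)}(x)$. By \eqref{ratio} and the randomness of $t_1$, this costs $\e$.
\item $y\in\cc Q_l(x)$. By the randomness of $t_2$, this costs $\e$.
\item $Y_l(x)\le\e$. By Markov's inequality, this costs $2\e$.
\end{itemize}
On what remains, $x$ and $y$ lie in the same box $B(\kappa,l)$ for all $\kappa\le\tau(x)$. Hence $\tau(y)=\tau(x)<\infty$ and $C(y)=C(x)$. But $x$ and $y$ lie in different cells of $\cc Q_{l+1}$, so one of them belongs to the set in \eqref{guess}. This has probability at most $2\e$, and the total is $8\e$. \qed

\section{Proof of Theorem~\ref{lin}}

The $a$-invariant sets form a $g$-invariant $\sigma$-algebra. By (F3), $a$-invariant measurable functions are constant on $R$-classes.

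\subsection{The coordinate $v$ becomes additive}
Put $c_n=\log J_{a^n}$ and let $\e>0$. Since $\psi$ is non-trivial, there are $\beta,s,T>0$ such that
\[
\mu_x^\xi\{y:|v(x,y)|\le T,\ s\le|\psi(x,y)|\le T\}\ge\beta
\]
for all $x$ outside a set of measure $\e$. Take $\delta$ from Theorem~\ref{cont} with $\e\beta$ in place of $\e$, and apply that theorem to $\pi=(a^n\times a^n)_*\pi_0$. Since $a$ preserves $\psi$, we get $\mu\{c_n\le\log(\delta/T)\}\le2\e$ for all $n\in\Z$. As $c_{-n}\circ a^n=-c_n$, the distributions of the $c_n$ are tight.

A tight real cocycle is a coboundary \cite{MS}. Indeed, average the images of $\mu\times\delta_0$ under the skew product $(x,r)\mapsto(ax,r+c_1(x))$. Tightness gives an invariant probability over $\mu$, and the medians of its conditional measures form a transfer function. So we can rescale $v$ to get $J_a=1$.

Since $a$ and $g$ commute and $v$ is non-trivial, $J_g\circ a=J_g$. Hence $J_g$ is constant on $R$-classes, and $\Delta(gx,gy)=\Delta(x,y)$. The distribution of $\Delta$ under $\pi_n$ is then independent of $n$. On atoms of $\xi$ we have $\Delta(x,y)=\Delta(o(x),y)/\Delta(o(x),x)$, so by (F2) this distribution converges to the point mass at $1$. By (F1), $\Delta=1$.

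We now have an additive, $a$-invariant cocycle $\sigma=(v,\psi):R\to\R^2$.

\subsection{Leafwise measures of $\sigma$}
The next construction is modelled on the product construction of leafwise measures for group actions; see, for example, \cite[Section 3]{So}. Put $\nu^n_x=\sigma(x,\cdot)_*\mu_x^{\xi_n}$. Give $X\times\R^2$ the probability $\mu\times\omega(t)\,dt$, where $\omega(t)=\frac14e^{-|t_1|-|t_2|}$. Let $\tilde\xi_n$ be the partition with atoms
\[
\{(y,t+\sigma(x,y)):y\in\xi_n(x)\}.
\]
At $(x,t)$, the conditional distribution of the $\R^2$-coordinate given $\tilde\xi_n$ is proportional to $\omega\cdot(\nu_x^n+t)$, where $+t$ denotes translation.

As $n\to-\infty$, these distributions converge weakly a.e.\ to the conditional distribution given $\cc I=\bigcap_n\tilde\xi_n$, by the reverse martingale theorem. So for a.e.\ $x$, suitable multiples of $\nu^n_x$ converge vaguely to a non-zero Radon measure $\nu_x$, which is defined up to a factor. The conditional distribution given $\cc I$ is proportional to $\omega\cdot(\nu_x+t)$. Passing to the limit, we get
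\begin{equation}\label{nu}
\nu_x\propto\nu_y+\sigma(x,y)\quad\text{on }R,\qquad
\nu_{gx}\propto\operatorname{diag}(J_g(x),\rho)_*\nu_x .
\end{equation}

Mod $0$, the $\sigma$-algebra $\cc I$ consists of the sets saturated for the relation $(x,t)\sim(y,t+\sigma(x,y))$, $(x,y)\in R$. The map $(x,t)\mapsto(ax,t)$ preserves this relation and the measure, so $\nu_{ax}\propto\nu_x$. Therefore $\nu_y\propto\nu_x$ on $R$. By \eqref{nu}, $\sigma(x,y)$ belongs to the closed group $\Gamma_x$ of translations that preserve $\nu_x$ up to a factor, and $\Gamma_y=\Gamma_x$.

Let $\Gamma_x^0$ be the identity component, a linear subspace. By \eqref{nu}, the number $\pi_n\{\sigma(x,y)\in\Gamma^0_x\}$ does not depend on $n$. Since $\Gamma_x/\Gamma_x^0$ is countable, (F2) shows that it tends to $1$. Thus $\sigma(x,y)\in\Gamma_x^0$ on $R$. It follows that $\nu_x$ is carried by $\Gamma^0_x$, and is Lebesgue measure on $\Gamma_x^0$ times the exponential of a linear function.

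\subsection{The subspace is a slanted line}
By $(*)$, $\Gamma_x^0$ is not contained in either axis. Suppose that $\Gamma^0_x=\R^2$ on a set $X_2$ of positive measure. This set is $R$-saturated. Over $X_2$, the variables $t_1$ and $t_2$ are conditionally independent given $\cc I$, with non-atomic distributions.

For $\delta>0$ let $\cc J$ be the partition by the value of $\lfloor t_1/\delta\rfloor$. Take two points $(x,t)$ and $(y,t')$ that are conditionally independent given $\tilde\xi_n\vee\cc J$. The distribution of $(x,y)$ is carried by $R$ and has marginals $\mu$. Moreover $|v(x,y)|<\delta$ and $\psi(x,y)=t_2'-t_2$.

As $n\to-\infty$, the distribution of $(t_2,t_2')$ over $X_2$ converges to that of two conditionally independent samples given $\cc I\vee\cc J$. By the independence of $t_1$ and $t_2$, this limit does not depend on $\delta$, and it gives no mass to the diagonal. So there are $s$ and $T$ such that, for every $\delta$ and a suitable $n$, the event $s\le|\psi|\le T$ has probability greater than $\mu(X_2)/2$. This contradicts Theorem~\ref{cont}.

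Hence $\Gamma_x^0$ is a line of finite slope $L(x)\ne0$, and $\psi=Lv$. Finally, for a.e.\ $x$ every $\nu_x^n$ is carried by $\{\sigma(x,y):y\in X'\}$. The closure of this set therefore contains the support of $\nu_x$, which is the whole line. \qed

\section{Proof of Theorem~\ref{factor}}\label{sfactor}

Choose $\g\in\Z^k$ at which the zero functional and the exponents of $(\alpha,\mu)$ and of $\alpha_0$ take different values whenever they are different functionals. Put $g=\alpha(\g)$, and use the notation of Section~\ref{pesin}. We identify an exponent with its value at $\g$. Since $\g$ can be replaced by $-\g$, it is enough to prove (1) for the positive exponents.

\subsection{The algebraic action}
There is a representation $\Phi$ of $\Z^k$ by automorphisms of the Lie algebra $\fg$ of $G$ such that
\[
\alpha_0(b)(\exp(w)z)=\exp(\Phi(b)w)\,\alpha_0(b)z.
\]
Let $\fg_\chi$ be its Lyapunov subspaces. The sum of those with $\chi>0$ is the Lie algebra of a simply connected nilpotent group $G^u$. This group acts freely on $M_0$, and its orbits are the unstable manifolds of $\alpha_0(\g)$.

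The sums $\bigoplus_{\chi\ge c}\fg_\chi$, $c>0$, form a central series. Refine it to a $\Phi$-invariant series with irreducible quotients. Each quotient $U$ is a line or a plane, on which $\Phi(b)$ is $e^{\chi(b)}$ times an isometry, for some exponent $\chi$.

Identify $(M,\mu)$ with the graph of $p$ in $M\times M_0$, and apply (P2) to $g\times\alpha_0(\g)$. We obtain an admissible partition $\xi^0$ of $M$ with $h(\xi^0)=h_\mu(g)$. Its relation $R^0$ consists of the pairs with $y\in W^u(x)$ and
\[
p(y)=\phi(x,y)p(x)\quad\text{for some }\phi(x,y)\in G^u .
\]
The action $\alpha$ preserves $R^0$.

\subsection{Parallel flags}
An \emph{oriented flag} is a complete flag with an orientation of each one-dimensional quotient. Consider the bundle over $M$ whose compact fibre at $x$ consists of the choices of an oriented flag in each $E_j(x)$ and in each $U$. The group $\Z^k$ acts on this bundle. The maps $\Delta^j_{x,y}$, together with the identity on the spaces $U$, define an equivariant holonomy along $R^0$.

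The lifts of $\mu$ to the bundle form a convex set, which is compact in the weak-$*$ topology of the families of conditional measures. Consider the lifts whose conditional measures are holonomy invariant on the atoms of $\xi^0_n$. They form a closed convex subset, being the fixed points of an averaging operator. This subset is non-empty, since we can transport a flag from one point of each atom. So the intersection of these subsets over $n$ is non-empty, and $\Z^k$ preserves it. By the Markov--Kakutani theorem, some lift is invariant under both $\Z^k$ and the holonomy.

Let $X$ be the product of the bundle with $[0,1)^k$. Give it the product of this lift and Lebesgue measure, and denote that measure again by $\mu$. The group $\R^k$ acts on $X$ by suspension: $b$ sends $(\hat x,u)$ to
\[
\big(\alpha(\lfloor u+b\rfloor)\hat x,\ u+b-\lfloor u+b\rfloor\big).
\]
We write $g$ for the action of $\g$, and regard functions on $M$ as functions on $X$.

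Define $\xi^1$ by requiring that two points lie over the same atom of $\xi^0$, that their flags correspond under the holonomy, and that they have the same $u$. Over an atom of $\xi^0$ the measure is a product, so $\xi^1$ is admissible and $h(\xi^1)=h(\xi^0)$.

Each $E_j$ has a single exponent. Hence the Lipschitz constants of $g^n$ on the fibres of $X\to M$ grow subexponentially, and these fibres are covered by $e^{o(n)}$ Bowen balls of any fixed radius. The fibre entropy is therefore zero, and $h(\xi^1)$ is the entropy of $g$ on $X$.

\subsection{Conditioning on the rank one factors}
For each positive exponent $\chi$ of $\alpha_0$, choose a non-zero vector $a_\chi\in\ker\chi$ in the plane spanned by $\Sigma$. Let $\cc Z$ be the $\sigma$-algebra generated by $u$ and by the invariant sets of all the $a_\chi$. It is $\R^k$-invariant. Let $\cc B$ be the $\sigma$-algebra generated by $p$.

\begin{lemma}\label{indep}
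$\cc Z$ and $\cc B$ are independent.
\end{lemma}

\begin{proof}
Let $\cc Y$ be an $\R^k$-invariant $\sigma$-algebra that contains that of $u$ and is independent of $\cc B$. Let $a=a_\chi$. Take bounded functions $f$ on $M_0$ and $\varphi$ on $X$, with $\int f\,d\mu_0=0$ and $\varphi$ measurable for $\cc Y$.

The vectors $\lfloor u+na\rfloor$ tend to infinity within finitely many cosets of $\Sigma$. So for each $u$, the functions $f\circ\alpha_0(\lfloor u+na\rfloor)$ tend weakly to $0$. Hence $((f\circ p)\varphi)\circ a^n$ tends weakly to $0$ in $L^2(\cc B\vee\cc Y)=L^2(\cc B)\otimes L^2(\cc Y)$, and therefore in $L^2(X)$. Thus $(f\circ p)\varphi$ is orthogonal to every $a$-invariant function.

This shows that adding the $a$-invariant sets to $\cc Y$ preserves independence from $\cc B$. Start with the $\sigma$-algebra of $u$ and add them for each $\chi$ in turn.
\end{proof}

Put $\xi=\xi^1\vee\cc Z$, and let $R$ be its relation. Every element of $\R^k$ preserves $R$. Lemmas~\ref{rel} and~\ref{indep} and Pesin's formula for $\mu_0$ give
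\begin{equation}\label{total}
h(\xi)-h(\xi\vee\cc B)=h(\cc Z\vee\cc B)-h(\cc Z)=h(\cc B)=\sum_{\chi>0}\chi(\g)\dim\fg_\chi .
\end{equation}

\subsection{Two filtrations}
The flags at a point of $X$ refine the central series to a series $G^u=G_0\supset\dots\supset G_{d'}=\{e\}$ with oriented one-dimensional quotients. This series is the same at $R$-related points. Let $\chi_1\le\dots\le\chi_{d'}$ be the exponents of the quotients. Let $T_i\subset R$ be the relation $\phi(x,y)\in G_i$.

On $T_{i-1}$, define $\psi_i(x,y)$ as $e^{\chi_i(u)}$ times the class of $\phi(x,y)$ in $G_{i-1}/G_i=\R$. This is an additive coordinate with kernel $T_i$. Each $b\in\R^k$ dilates it by the constant $e^{\chi_i(b)}$. The relation $T_{d'}$ is that of $\xi\vee\cc B$. Apply Lemma~\ref{drop} to each $\psi_i$ and add. Comparison with \eqref{total} shows that
\begin{equation}\label{nontriv}
\text{each $\psi_i$ is non-trivial on $T_{i-1}$ at a.e.\ point.}
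\end{equation}

Now let $d=\dim E_1+\dots+\dim E_\ell$ and $d_j=\dim E_1+\dots+\dim E_{j-1}$. We define relations $R=S_0\supset\dots\supset S_d$. For $r=d_j+l$ with $0\le l<\dim E_j$, the relation $S_r$ consists of the pairs in $R$ such that $y\in W^j(x)$ and $w_j(x,y)$ lies in the member of codimension $l$ of the flag in $E_j(x)$. The relation $S_d$ is the diagonal.

On $S_r$, let $v_{r+1}(x,y)$ be the class of $w_j(x,y)$ modulo the next member of the flag, measured in the quotient norm. By Lemma~\ref{coords} and the parallelism of the flags, $v_{r+1}$ is a coordinate with kernel $S_{r+1}$. Every element of $\R^k$ dilates it, and $\frac1n\log J_{g^n}\to\lambda_j$ a.e. We call $\lambda_j$ the exponent of $v_{r+1}$.

Each $S_r\cap T_i$ is obtained from $R$ by taking successive kernels. So it is the relation of an admissible partition finer than $\xi$.

\subsection{Conclusion of the proof}\label{match}
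By \eqref{nontriv}, for a.e.\ $x$ and each $i$ there is a largest $r=r(i)\in\{1,\dots,d\}$ such that $\psi_i$ is non-trivial on $S_{r-1}\cap T_{i-1}$ at $x$. As a function of $x$, the number $r(i)$ is invariant under $g$ and all $a_\chi$. So $X$ splits into finitely many invariant $\xi$-measurable pieces on which every $r(i)$ is constant. We work on any piece of positive measure.

Let $r=r(i)$. On $S_{r-1}\cap T_{i-1}$ the coordinates $v_r$ and $\psi_i$ satisfy $(*)$, and $a=a_{\chi_i}$ satisfies the hypotheses of Theorem~\ref{lin}. Hence
\begin{equation}\label{slope}
\psi_i=L\,v_r\quad\text{on }S_{r-1}\cap T_{i-1},\qquad L\ne0 .
\end{equation}
Applying $g^n$ gives $L(g^nx)J_{g^n}(x)=e^{n\chi_i(\g)}L(x)$. Since $\frac1n\log|L\circ g^n|\to0$ in measure, the exponent of $v_r$ is $\chi_i$.

The map $i\mapsto r(i)$ is injective. Indeed, suppose that $i<i'$ and $r(i)=r(i')=r$. By \eqref{slope}, $S_{r-1}\cap T_i\subset S_r$, so
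\[
S_{r-1}\cap T_{i'-1}=S_r\cap T_{i'-1}.
\]
But $\psi_{i'}$ is non-trivial on the first of these relations and vanishes on the second. This proves (1).

Under the assumption of (2), the non-zero exponents of $\alpha_0$ exhaust those of $(\alpha,\mu)$. The entropy $h_\mu(g)$ is at least that of $\alpha_0(\g)$. So Ruelle's inequality is an equality for both $g$ and $g^{-1}$, and (P3) applies. \qed

\section{Proof of Theorem~\ref{main}}

\subsection{Reduction to nilmanifolds}
The map $p$ has degree one, so it is onto. The probabilities projecting to $\mu_0$ thus form a non-empty compact convex set, in which $\Z^k$ has a fixed point. So large measures exist.

Let $G/\Lambda\to M$ be the finite cover given by the subgroup of translations in $\pi_1(M)$. This subgroup is characteristic, so all homeomorphisms of $M$ lift. The map $p$ lifts to a map that is homotopic to the identity and commutes with the deck group. The lifts of the elements of $\alpha$ form a finite extension of $\Z^k$. It contains a subgroup of finite index isomorphic to $\Z^k$, and the lift of $p$ semi-conjugates this subgroup to a lift of the corresponding part of $\alpha_0$. Large measures lift to large measures invariant under the deck group, and conclusions (1)--(4) descend.

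We may therefore assume that $M=G/\Lambda$ is a nilmanifold. Passing to a finite index subgroup and moving the base point, we may also assume that $\alpha_0$ acts by automorphisms.

An action by nilmanifold automorphisms without rank one factors has a subgroup $\Sigma\cong\Z^2$ whose non-trivial elements are all ergodic (\cite{St}, \cite[Lemma 2.9]{RHW}). Such a subgroup is mixing \cite[Theorem 1.2]{GS}. In particular $\mu_0$ is ergodic, so the ergodic components of a large measure are large. Theorem~\ref{factor} gives (2) and (3) for every ergodic large measure. It remains to prove (1) and (4).

\subsection{Linearity of the semi-conjugacy}
Fix an ergodic large measure $\mu$ and keep the notation of Section~\ref{sfactor}. By (3), the same $\g$ serves for all such measures.

Lift $p$ and the unstable manifolds to $G$. Points whose backward orbits converge are mapped by $p$ to points with the same property. So $p(y)=\phi(x,y)p(x)$ for \emph{all} $y\in W^u(x)$, where $\phi(x,\cdot):W^u(x)\to G^u$ is continuous. Let $G^{(j)}$ be the subgroup with Lie algebra $\bigoplus_{i\ge j}\fg_{\lambda_i}$, so that $G^{(j)}/G^{(j+1)}=\fg_{\lambda_j}$.

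\begin{proposition}\label{graded}
For a.e.\ $x$ and each $j$ there is a linear isomorphism $L_j(x):E_j(x)\to\fg_{\lambda_j}$ with the following property. For every $y\in W^j(x)$ we have $\phi(x,y)\in G^{(j)}$, and its class modulo $G^{(j+1)}$ is $L_j(x)w_j(x,y)$.
\end{proposition}

\begin{proof}
We work on one of the pieces of $X$ from Section~\ref{match}. Now $d=d'$, and $i\mapsto r(i)$ is a bijection that preserves exponents. So Theorem~\ref{lin} applies to every $v_r$, and we rescale $v_r$ as in that theorem.

\emph{Step 1: typical points are dense.} Let $X'$ have full measure. Shrinking it countably many times, we may assume that for all $x\in X'$ and all $r$ the values $v_r(x,y)$, $y\in X'$, are dense in $\R$. Going down the flag and using Lemma~\ref{coords}(3), we see that the vectors $w_j(x,y)$ with $y\in X'$ and $(x,y)\in S_{d_j}$ are dense in $E_j(x)$.

The map $w_j(x,\cdot)$ is open, and its fibre through such a point $y$ is $W^{j+1}(y)$. By descending induction on $j$, these points $y$ project to a dense subset of $W^j(x)$.

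\emph{Step 2: the quotient map.} If $i\le d_j$, then $r(i)\le d_j$, so $\psi_i$ vanishes on $S_{d_j}\cap T_{i-1}$. By induction on $i$ we get $S_{d_j}\subset T_{d_j}$. By Step 1 and continuity, $\phi(x,W^j(x))\subset G^{(j)}$ for a.e.\ $x$.

Let $\bar\phi(y)\in\fg_{\lambda_j}$ be the class of $\phi(x,y)$. It is continuous on $W^j(x)$, and it is constant on the fibres of $w_j(x,\cdot)$ through a dense set of points. Since $w_j(x,\cdot)$ is open and onto, $\bar\phi$ is constant on all fibres. Hence $\bar\phi=F_x\circ w_j(x,\cdot)$ with $F_x$ continuous. The maps $F_x$ are equivariant, and on $S_{d_j}$
\begin{equation}\label{trans}
F_x\big(w_j(x,y)+\Delta^j_{x,y}z\big)=F_x\big(w_j(x,y)\big)+F_y(z).
\end{equation}

\emph{Step 3: $F_x$ is a polynomial.} Let $a=a_{\lambda_j}$. Choose measurable linear coordinates $z_1,z_2,\dots$ on $E_j(x)$ such that the flag consists of the spaces $\{z_1=\dots=z_l=0\}$, and $z_l\circ w_j=v_{d_j+l}$ wherever the latter is defined. The derivatives of $g$ and $a$, and the affine maps $z\mapsto w_j(x,y)+\Delta^j_{x,y}z$, are triangular in these coordinates. So for each $l$ they induce maps of the space $\R^l$ of the first $l$ coordinates.

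A \emph{family of level $l$} is a measurable family of subspaces $\cc F_x\subset C(\R^l)$, of bounded dimension, that are carried to one another by all these induced maps. By \eqref{trans}, the constants and the components of $F_x$ span a family of level $\dim E_j$. We show by induction on $l$ that every family of level $l$ consists of polynomials. This is trivial for $l=0$.

Let $\cc L_x\subset C(\R)$ be the space of restrictions of $\cc F_x$ to the $z_l$-axis, and write $d_j+l=r=r(i)$. Since $J_a=1$ for $v_r$, we have $\cc L_{ax}=\cc L_x$. So $\cc L_x$ is constant on $R$-classes. For $(x,y)\in S_{r-1}\cap T_{i-1}$ we have $\Delta(x,y)=1$, so the corresponding affine map acts on the $z_l$-axis as translation by $v_r(x,y)$. These numbers are dense in $\R$. Hence $\cc L_x$ is invariant under all translations, and so it consists of exponential polynomials.

Let $\Omega(x)$ be the largest modulus of an exponent occurring in $\cc L_x$. Then $\Omega(g^nx)=\Omega(x)/J_{g^n}(x)$, which tends to $0$ in measure. So $\Omega=0$, and $\cc L_x$ consists of polynomials of degree less than a constant $D$.

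Apply this at the typical points $y$ of Step 1. Every $f\in\cc F_x$ is a polynomial of degree less than $D$ on a dense set of lines parallel to the $z_l$-axis, hence on all such lines. Thus
\[
f=\sum_{c<D}z_l^c\,f_c(z'),\qquad z'=(z_1,\dots,z_{l-1}),
\]
with $f_c$ continuous. Let $\cc F_x'$ be the span of the products $Pf_c$, where $f\in\cc F_x$ and $P$ is a polynomial in $z'$ of degree at most $c$. Composition with a triangular affine map $(z',z_l)\mapsto(Az',\beta z_l+\gamma(z'))$ replaces $f_c$ by
\[
\beta^c\sum_{n\ge c}\binom nc\gamma^{\,n-c}\,f_n\circ A .
\]
Since $\deg(P\gamma^{n-c})\le n$, the spaces $\cc F'_x$ form a family of level $l-1$. By induction the $f_c$ are polynomials, and so is $f$.

\emph{Step 4: $F_x$ is a linear isomorphism.} We have $F_x(0)=0$. By equivariance, the homogeneous part of degree $c$ of $F_{g^nx}$ has norm at most $e^{n(1-c)\lambda_j+o(n)}$. By recurrence it vanishes a.e.\ for $c\ge2$. So $F_x$ is linear.

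For $d_j<i\le d_j+\dim E_j$, the coordinate $\psi_i$ is non-trivial on $S_{r(i)-1}\cap T_{i-1}\subset S_{d_j}$. So the image of $F_x$ has a non-zero class in each quotient of the flag in $\fg_{\lambda_j}$, and $F_x$ is onto. The two dimensions are equal.
\end{proof}

\subsection{Uniqueness and measurable isomorphism}
\begin{lemma}\label{degree}
For a.e.\ $x$, the map $\phi^u=\phi(x,\cdot):W^u(x)\to G^u$ takes the value $e$ only at $x$, where its local degree is $\pm1$. For each compact $K\subset G^u$ there is a closed disc $D\subset W^u(x)$, with $x$ in its interior, such that $\phi^u(\partial D)\cap K=\emptyset$.
\end{lemma}

\begin{proof}
If $y\in W^j(x)\setminus W^{j+1}(x)$, then by Proposition~\ref{graded} the $\fg_{\lambda_j}$-component of $\log\phi^u(y)$ is $L_j(x)w_j(x,y)\ne0$. This proves the first claim.

Extend each $L_j(x)w_j(x,\cdot)$ from the local leaf of $W^j(x)$ to a $C^1$ map on a neighbourhood of $x$ in $W^u(x)$. Let $\Theta$ be the direct sum of these extensions. Its derivative at $x$ is block triangular with invertible diagonal blocks. A point $y\ne x$ near $x$ lies, for some $j$, on the local leaf of $W^j$ and not on that of $W^{j+1}$. There the $j$-th components of $\Theta$ and $\log\phi^u$ are equal and non-zero. So the linear homotopy between these two maps vanishes only at $x$, and the local degree is $\pm1$.

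Choose measurably a small disc $D(x)$ about $x$. The image of its boundary is at a positive distance from $e$. By recurrence this distance is bounded below at infinitely many of the points $g^{-n}x$. Since $\alpha_0(\g)$ expands $G^u$, we can take $D=g^nD(g^{-n}x)$ for a large such $n$.
\end{proof}

Call a point \emph{good} if Lemma~\ref{degree} holds at it for both $g$ and $g^{-1}$. We write $G^s$ and $\phi^s$ for the objects associated with $g^{-1}$. Every ergodic large measure is carried by a Borel set of good points.

\begin{lemma}\label{index}
The map $p$ is injective on the set of good points.
\end{lemma}

\begin{proof}
Suppose that two good points have the same image. Choose lifts $x,x'\in G$ with $p(x)=p(x')=z$, and consider $\phi^u$ on $W^u(x)$ and $\phi^s$ on $W^s(x')$. Let $p_t:G\to G$ be the lift of a homotopy from $p_0=\mathrm{id}$ to $p_1=p$. All the elements $p_t(y)p(y)^{-1}$ lie in a compact set $C$. Define
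\[
\Xi_t:W^u(x)\times W^s(x')\to G,\qquad \Xi_t(y,y')=p_t(y')^{-1}p_t(y).
\]

If $\Xi_t(y,y')=e$, then $\phi^s(y')\phi^u(y)^{-1}\in C^{-1}C$. Multiplication $G^s\times G^u\to G$ is a diffeomorphism, because $G$ is simply connected and nilpotent and the two Lie algebras are complementary. So $\phi^u(y)$ and $\phi^s(y')$ lie in fixed compact sets. By Lemma~\ref{degree}, there are discs $D\ni x$ and $D'\ni x'$ such that no $\Xi_t$ takes the value $e$ on $\partial(D\times D')$.

Now $\Xi_1(y,y')=z^{-1}\phi^s(y')^{-1}\phi^u(y)z$ is the product map $\phi^u\times\phi^s$ followed by a diffeomorphism. Its degree on $D\times D'$ over $e$ is therefore $\pm1$. So $\Xi_0$ also takes the value $e$, which means that there is a point $y\in W^u(x)\cap W^s(x')$.

At this point $\phi^u(y)z=p(y)=\phi^s(y)z$. Since $G^u\cap G^s=\{e\}$, we get $\phi^u(y)=\phi^s(y)=e$. By Lemma~\ref{degree}, $x=y=x'$.
\end{proof}

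Any two ergodic large measures are carried by a common Borel set on which $p$ is injective, and they have the same image $\mu_0$. Hence they are equal. By ergodic decomposition the large measure is unique, and $p$ is injective on a set of full measure. This proves (1) and (4). \qed

\section{Beyond the case of an algebraic factor}

The algebraic factor enters the proofs in two ways. It supplies the additive coordinates $\psi_i$, and its mixing allows us to condition on $\cc Z$ without losing its entropy. Neither is available for a general positive entropy measure. So our results do not decide the conjecture in \cite[Section 2.1]{KRH2} on conditional measures of general strongly simple actions.

Two further questions are not treated here. Theorem~\ref{main}(4) does not assert that the full preimage of almost every point is a single point. Also, we prove no regularity of $p$ along stable and unstable manifolds beyond Proposition~\ref{graded}; more would be needed to extend the cocycle rigidity theorem of \cite{KRH2} by the method used there.

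\end{document}
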